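# Large deviations for a spatially inhomogeneous Boltzmann gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a full large deviation principle for a gas of particles which move on the torus and undergo random hard-sphere collisions of finite range. The velocities range over $\mathbb R^d$, $d\ge2$, the time horizon is arbitrary, and the upper and lower bounds agree at every path of the empirical measure and the collision flux. Letting the range tend to zero then gives the action of the inhomogeneous Boltzmann equation. In this limit the upper bound holds on all closed sets, and the lower bound holds at every path whose density is slightly better than square integrable. The main step discards the singular part of a control and restores the kinetic equation by a linear corrector, whose cost vanishes by an entropy estimate.

## 1. Introduction

### 1.1. The Boltzmann gas

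A dilute gas of hard spheres with phase space $X=\mathbb T^d\times\mathbb R^d$, $d\ge2$, is described by the Boltzmann equation
$$\mathcal Df:=(\partial_t+v\cdot\nabla_x)f=\iint B\,(f'f'_*-ff_*)\,dv_*\,\sigma(d\omega).\tag{1.1}$$
Here $\sigma$ is the uniform probability on $\mathbb S^{d-1}$, $B=|(v-v_*)\cdot\omega|$, and $f_*,f',f'_*$ are the values of $f(t,x,\cdot)$ at $v_*$ and at
$$v'=v-((v-v_*)\cdot\omega)\omega,\qquad v'_*=v_*+((v-v_*)\cdot\omega)\omega .$$

We study the stochastic particle model of (1.1) with delocalised collisions. Let $K\ge0$ be an even Lipschitz function on $\mathbb T^d$ with $K(0)>0$. Its support may be arbitrarily small. Between collisions, $N$ particles $(x_i,v_i)$ move freely. Each ordered pair $(i,j)$ collides, with parameter in $d\omega$, at rate
$$\frac1{2N}K(x_i-x_j)\,|(v_i-v_j)\cdot\omega|\,\sigma(d\omega),$$
and its velocities then become $(v_i',v_j')$. Initially the particles are independent, with probability density
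$$f^{\rm in}=e^{-\beta|v|^2+U(x,v)},\qquad \beta>0,\quad U\text{ continuous},\quad \sup_x|U(x,v)|=o(|v|^2).$$

Fix $T>0$. We observe the empirical measure $\pi^N_t=N^{-1}\sum_i\delta_{(x_i(t),v_i(t))}$ and the empirical flux $Q^N$. The latter gives mass $1/N$ to the incoming data $(t,x_i,v_i,x_j,v_j,\omega)$ of each collision in $[0,T]$.

### 1.2. Large deviations in kinetic theory

Laws of large numbers for gases with delocalised collisions were proved by Cercignani [6] and by Graham and Méléard [12]. Rezakhanlou [17] derived the solutions of DiPerna and Lions [7] from a stochastic hard-sphere model. Erbar and He [9] passed from the delocalised equation to (1.1).

Large deviations are less well understood. In the spatially homogeneous case, Léonard [14] proved an upper bound. Lower bounds for fluxes with finite second moment were obtained in [1, 2, 13]. Heydecker [13] showed that Léonard's rate function is too small on the solutions with increasing energy of Lu and Wennberg [15]. Basile, Benedetto, Bertini and Caglioti [1] found that such solutions cost a multiple of their energy gain.

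For inhomogeneous gases, Rezakhanlou [16] treated one space dimension and finitely many velocities. Bouchet [4] derived the action of (1.1) formally. Bodineau, Gallagher, Saint-Raymond and Simonella [3] justified it for Newtonian hard spheres on a short time interval. Their lower bound holds for strong solutions of a Boltzmann equation with a Lipschitz bias. The restriction of lower bounds to regular paths is the recurring obstacle in these works; see the discussions in [13, 19]. To our knowledge, matching bounds were not known for any inhomogeneous Boltzmann gas with continuous velocities.

### 1.3. Main results

The spaces $\Upsilon$ and $\mathcal M$ of paths and fluxes, and the notions of admissible and mild pair, are defined in Section 2. Put $l(g)=g\log g-g+1$. Let $\operatorname{Ent}(Q|A)=\int l(dQ/dA)\,dA$, with value $\infty$ unless $Q\ll A$. Write
$$E(\mu)=\mu(|v|^2),\qquad \mathcal E(\pi)=\sup_{t\le T}E(\pi_t),\qquad \kappa=K(x-x_*)B,$$
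$$m^\pi=\tfrac12\,dt\,\pi_t(dx,dv)\,\pi_t(dx_*,dv_*)\,\sigma(d\omega),\qquad A^\pi=\kappa\,m^\pi .$$
The initial and dynamical costs are
$$S(\pi)=\operatorname{Ent}(\pi_0|f^{\rm in})+\beta\big(\mathcal E(\pi)-E(\pi_0)\big),\qquad J(\pi,Q)=\operatorname{Ent}(Q|A^\pi),$$
with $S(\pi)=\infty$ if $\mathcal E(\pi)=\infty$.

**Theorem 1.1 (Large deviation principle).** *The pairs $(\pi^N,Q^N)$ satisfy the large deviation principle on $\Upsilon\times\mathcal M$ with speed $N$ and good rate function*
$$I(\pi,Q)=\begin{cases}S(\pi)+J(\pi,Q)&\text{if }(\pi,Q)\text{ is admissible},\\ \infty&\text{otherwise.}\end{cases}$$

Admissibility only requires the balance equation, bounded energy and constant total momentum.

Next we let the range vanish. Fix a smooth even probability density $\eta$ supported in the unit ball. Put $\eta_\varepsilon=\varepsilon^{-d}\eta(\cdot/\varepsilon)$ and take $K=K_\varepsilon=\eta_\varepsilon*\eta_\varepsilon$, $\varepsilon<1/4$. We denote the corresponding law and functionals by $\mathbb P_\varepsilon$, $J_\varepsilon$, $I_\varepsilon$.

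For a weakly continuous path $f$ of probability densities with bounded energy and constant total momentum, set
$$a^f=\tfrac12Bff_*,\qquad \mathcal I(f)=S(f)+\inf\{\operatorname{Ent}(q|a^f):(f,q)\text{ is mild}\}.$$
Set $\mathcal I=\infty$ on all other paths. The infimum is the flux form of the action in [3, 4]. Let $\mathcal R$ be the class of paths for which, for some $\theta>0$,
$$\int f\,(1+|v|)\,(1+|v|+f)^\theta\,dv\in L^2((0,T)\times\mathbb T^d).\tag{1.2}$$

**Theorem 1.2 (Boltzmann action).** *For every closed $\mathcal F\subset\Upsilon$ and every open $\mathcal G\subset\Upsilon$,*
$$\limsup_{\varepsilon\to0}\limsup_{N\to\infty}\frac1N\log\mathbb P_\varepsilon(\pi^N\in\mathcal F)\le-\inf_{\mathcal F}\mathcal I,$$
$$\liminf_{\varepsilon\to0}\liminf_{N\to\infty}\frac1N\log\mathbb P_\varepsilon(\pi^N\in\mathcal G)\ge-\inf_{\mathcal G\cap\mathcal R}\mathcal I .$$

Condition (1.2) involves no smoothness, no smallness and no assumption on the bias. It holds, for instance, if $f\le\varrho(t,x)(1+|v|)^{-s}$ with $s>d+1$ and $\varrho\in L^p$, $p>2$. We do not know whether it can be removed from Theorem 1.2. The limits are taken in the stated order, and we make no claim about Newtonian hard spheres.

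### 1.4. Proof strategy

The main task is to approximate a pair of finite cost by pairs with bounded controls. Our argument resembles a step in the work of Shen, Li and Sun [18] on the primitive equations with jumps, which builds on [5, 8]. They feed a change in the control forcing into an auxiliary linear equation that has an $L^1$ estimate. The entropy bound on the control makes the tail of this forcing small.

Here we remove the collisions at which the control, the velocities or $1/\kappa$ exceed a power of $1/\delta$. By the entropy bound, their mass is $o(1/\log(1/\delta))$. The resulting error becomes the source of a linearised collision equation, whose solution provides additional collisions that restore the balance equation exactly. Its $L^1$ estimate does not depend on the velocity scale. Each added collision costs $O(\log(1/\delta))$, so the correction has vanishing cost.

Spatial dependence creates three difficulties. Smoothing in velocity does not commute with transport, and smoothing in position moves colliding pairs out of range. The corrector absorbs both errors. However, collisions cannot move mass in space, so the velocity truncation must preserve the continuity equation exactly. We arrange this by returning the mass and momentum of the fast particles to slow ones at the same position.

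We also use two known devices. Gaussian convolution commutes with collisions, as in [1, 2], and energy can be stored in a few fast particles, as in [15].

For Theorem 1.2, the upper bound adapts the compactness method of [7] to controlled equations. For the lower bound we keep the path fixed and delocalise its flux. This suffices because Theorem 1.1 requires no regularity.

### 1.5. Organisation of the paper

Section 2 fixes the framework. Section 3 constructs the corrector and the approximating pairs. Theorems 1.1 and 1.2 are proved in Sections 4 and 5.

## 2. Mathematical framework

### 2.1. Functional spaces and fluxes

Let $\mathcal P$ be the space of probability measures on $X$, with the bounded Lipschitz metric $d_{BL}$. Let $\Upsilon=D([0,T];\mathcal P)$ carry the Skorokhod topology. Put $Z=[0,T]\times X\times X\times\mathbb S^{d-1}$, and let $\mathcal M$ be the space of finite nonnegative measures on $Z$, with the weak topology. Densities are taken with respect to Lebesgue measure and $\sigma$. We write $V_R=\{|v|\le R\}$.

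Let $\Theta:Z\to Z$ replace $(v,v_*)$ by $(v',v'_*)$. For fixed $\omega$ this is an orthogonal reflection of $\mathbb R^{2d}$. It preserves $\kappa$ and commutes with the exchange of the two particles. Set
$$\bar\nabla\varphi=\varphi(x,v')+\varphi(x_*,v'_*)-\varphi(x,v)-\varphi(x_*,v_*).$$
For a measure $Q$ on $Z$, let $Q^-$ be the sum of its marginals in $(t,x,v)$ and in $(t,x_*,v_*)$. Put $Q^+=(\Theta_\#Q)^-$ and $\operatorname{div}Q=Q^+-Q^-$. Thus $(\operatorname{div}Q)(\varphi)=Q(\bar\nabla\varphi)$.

A *local flux* is a function $q(t,x,v,v_*,\omega)\ge0$, regarded as a measure carried by $\{x_*=x\}$.

### 2.2. Notions of solution

**Definition 2.1 (Admissible pair).** A pair $(\pi,Q)\in\Upsilon\times\mathcal M$ is *admissible* if $\mathcal E(\pi)<\infty$, the momentum $\pi_t(v)$ is constant, and
$$\pi_t(\varphi_t)-\pi_0(\varphi_0)-\int_0^t\pi_s(\mathcal D\varphi_s)\,ds=Q(1_{[0,t]}\bar\nabla\varphi)\tag{2.1}$$
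for all $t\le T$ and $\varphi\in C^1_b([0,T]\times X)$.

The empirical pair is admissible. For every admissible pair, (2.1) gives
$$d_{BL}(\pi_t,\pi_s)\le\mathcal E(\pi)^{1/2}(t-s)+4Q((s,t]),\qquad s<t.\tag{2.2}$$

**Definition 2.2 (Regular pair).** An admissible pair of densities $(f,q)$ is *regular* if the following hold for some $R$.

1. The density $f$ vanishes for $|v|>R$ and is bounded above and away from zero for $|v|\le R$.
2. We have $q=gA^f$, where the control $g$ is bounded and vanishes unless $v,v_*,v',v'_*\in V_R$.

**Definition 2.3 (Mild pair).** A path of densities $f$ and a local flux $q$ form a *mild pair* if $s\mapsto q^\pm(s,x+sv,v)$ is integrable on $[0,T]$ for almost every $(x,v)$ and, for each $t$,
$$f_t(x+tv,v)=f_0(x,v)+\int_0^t(q^+-q^-)(s,x+sv,v)\,ds\quad\text{a.e.}$$

The choice $q=a^f$ gives the mild solutions of (1.1) considered in [7].

**Lemma 2.4.** *Let admissible pairs $(\pi^n,Q^n)$ converge to $(\pi,Q)$, with $\sup_n\mathcal E(\pi^n)<\infty$. Then $A^{\pi^n}\to A^\pi$ in $\mathcal M$. If $Q$ charges no fixed time, then $(\pi,Q)$ is admissible and $\pi$ is continuous.*

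*Proof.* We have $\pi^n_t\to\pi_t$ at $t=0$, at $t=T$ and at the continuity points of $\pi$. By the energy bound, this convergence extends to continuous test functions of linear growth. This proves the first claim. It also gives (2.1) and conservation of momentum at these times. Right continuity extends both to all times, and (2.2) gives continuity. ∎

### 2.3. Some inequalities

For finite measures on $Z$ we use the classical formula
$$\operatorname{Ent}(Q|A)=\sup_{\Phi\in C_c(Z)}\{Q(\Phi)-A(e^\Phi-1)\}.\tag{2.3}$$
In particular, $\operatorname{Ent}$ is jointly lower semicontinuous. Since $g\Phi\le l(g)+e^\Phi$, every measurable $\Phi\ge0$ satisfies
$$Q(\Phi)\le\operatorname{Ent}(Q|A)+A(e^\Phi).\tag{2.4}$$
Since $l(g)\ge\frac12g\log\Lambda$ for $g\ge\Lambda\ge e^2$, we also have
$$Q\le\Lambda A+Q'\quad\text{for some }Q'\ge0\text{ with }Q'(1)\le2\operatorname{Ent}(Q|A)/\log\Lambda .\tag{2.5}$$

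Put $H(f)=\int f\log f$, with $H=\infty$ on measures without density. The inequality
$$u\log u\ge-u\Phi-e^{-\Phi},\qquad u\ge0,\ \Phi\in\mathbb R,\tag{2.6}$$
controls its negative part. On sets of bounded energy, $H$ is bounded below and lower semicontinuous. If $\mathcal E(\pi)<\infty$, then
$$S(\pi)=H(\pi_0)-\pi_0(U)+\beta\mathcal E(\pi).\tag{2.7}$$
The Donsker–Varadhan formula gives $S=\sup S_{\varphi,\lambda}$, where $\varphi\in C_b(X)$, $0<\lambda<\beta$ and
$$S_{\varphi,\lambda}(\pi)=\pi_0(\varphi)+\lambda\mathcal E(\pi)-\log\int e^{\varphi+\lambda|v|^2}f^{\rm in}.\tag{2.8}$$
As $\mathcal E$ is lower semicontinuous on $\Upsilon$, so are $S_{\varphi,\lambda}$ and $S$. Moreover, $\mathcal E(\pi)$ and $H(\pi_0)$ are bounded on sublevel sets of $S$.

**Lemma 2.5.** *Let $I(\pi,Q)<\infty$ and $r=dQ/dm^\pi$. Then*
$$W:=|\log r|+|\log\kappa|+\log(1+|v|+|v_*|)\in L^1(Q),$$
*and*
$$J(\pi,Q)=Q(\log r)-Q(\log\kappa)-Q(1)+A^\pi(1).\tag{2.9}$$

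*Proof.* Apply (2.4) with $\Phi=\log(1+|v|+|v_*|)$ and with $\Phi=\log^-\kappa$. In both cases $A^\pi(e^\Phi)\le C(1+\mathcal E(\pi))$. The first choice also controls $\log^+\kappa$. Finally, $|\log(r/\kappa)|\in L^1(Q)$ because $J$ and $A^\pi(1)$ are finite. ∎

## 3. Approximation by regular pairs

### 3.1. The linear corrector

**Lemma 3.1.** *There is $C=C(d,K)$ with the following property. Let $R\ge1$, and let $s\in L^\infty([0,T]\times X)$ vanish for $|v|>R$. Suppose that, for almost every $t$,*
$$\int s\,dv=0\ \text{ for a.e. }x,\qquad\iint s\,v\,dx\,dv=0,\qquad\iint s\,|v|^2\,dx\,dv=0.\tag{3.1}$$
*Then there is a density $c\ge0$ on $Z$ such that*
$$\operatorname{div}c=s,\qquad\|c\|_1\le C\|s\|_1,\qquad\|c\|_\infty\le C\|s\|_\infty .$$
*On $\{c>0\}$ we have $v,v_*,v',v'_*\in V_R$ and $\kappa\ge R/C$.*

*Proof.* The scaling $s=R^{-d}\hat s(v/R)$, $c=R^{-2d}\hat c(v/R,v_*/R)$ reduces the claim to $R=1$. We construct $c$ at each time from one bounded linear operator, so measurability in $t$ is automatic.

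*The linear equation.* Let $k$ be the normalised indicator of a small centred ball on which $K\ge K(0)/2$. For $\alpha\ge0$ put
$$\Gamma_\alpha=\{(v,v_*,\omega):v,v_*,v',v'_*\in V_1,\ B\ge\alpha\}.$$
On $L^2(\mathbb T^d\times V_1)$ define $L\varphi=\operatorname{div}\big(k(x-x_*)1_{\Gamma_\alpha}\bar\nabla\varphi\big)$. This operator is bounded and self-adjoint, with quadratic form $\int k1_{\Gamma_\alpha}|\bar\nabla\varphi|^2$. By symmetry,
$$\tfrac14L\varphi=L_1\varphi+k*L_2\varphi .$$
The convolution acts in $x$, while $L_1,L_2$ act in $v$:
$$L_1\varphi=\int1_{\Gamma_\alpha}\big(\varphi(v)-\varphi(v')\big)\,dv_*\,d\sigma=:\nu\varphi-L_3\varphi,$$
$$L_2\varphi=\int1_{\Gamma_\alpha}\big(\varphi(v_*)-\varphi(v'_*)\big)\,dv_*\,d\sigma .$$
Both $L_1$ and $L_2$ annihilate constants and take values in the space $L^2_0(V_1)$ of functions with mean zero.

Write $v_*=v+\tau\omega+y$ with $y\perp\omega$, so that $v'=v+\tau\omega$ and $v'_*=v+y$. The image of $d\tau\,d\sigma$ under $w=\tau\omega$ has density $C|w|^{1-d}$. The image of $dy\,d\sigma$ under $w=y$ has density $C|w|^{-1}$. Hence $L_2$ and $L_3$ have integral kernels bounded by $C|v-w|^{1-d}$. They are norm limits of Hilbert–Schmidt operators, and thus compact on $L^2(V_1)$.

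*The null space for $\alpha=0$.* Suppose $L\varphi=0$, so that $\bar\nabla\varphi=0$ almost everywhere on the support of $k1_{\Gamma_0}$. This relation is invariant under simultaneous translations of the two particles. It therefore holds everywhere for a mollification of $\varphi$, on a slightly smaller velocity ball.

Taking $\omega$ parallel to $v_*-v$ shows that $\varphi(x,\cdot)-\varphi(x_*,\cdot)$ is constant when $x,x_*$ are close. Hence $\varphi=\varphi_1(x)+\varphi_2(v)$. For small orthogonal vectors $p,p'$,
$$\varphi_2(v+p)+\varphi_2(v+p')=\varphi_2(v)+\varphi_2(v+p+p').$$
Thus $D^2\varphi_2=\gamma(v)\,\mathrm{Id}$. For $j\ne i$ we get $\partial_i\gamma=\partial_j(\partial_i\partial_j\varphi_2)=0$. Removing the mollification, we find
$$\ker L=\mathcal N:=\{\varphi_1(x)+b\cdot v+b_0|v|^2:\ b\in\mathbb R^d,\ b_0\in\mathbb R\}.$$
The form of $L_1$ is $\frac12\int1_{\Gamma_0}|\varphi(v')-\varphi(v)|^2$. The same mollification and choice of $\omega$ show that its null space consists of the constants.

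*Spectral gaps.* If $|v_*|\le\frac12$ and $\frac14|v|^2\le(v\cdot\omega)^2\le\frac34|v|^2$, then $v',v'_*\in V_1$. Hence $\inf\nu>0$ for $\alpha=0$. By the Fredholm alternative, $L_1$ is coercive on $L^2_0(V_1)$. The operator $k*L_2$ is compact on $L^2(\mathbb T^d;L^2_0(V_1))$. A second application of the Fredholm alternative shows that $L$ is coercive on $\mathcal N^\perp$.

Replacing $\Gamma_0$ by $\Gamma_\alpha$ changes $\nu$ by at most $C\alpha$, and changes both quadratic forms by at most $C\alpha\|\varphi\|_2^2$. Fix $\alpha>0$ so small that all three lower bounds persist. Then $L$ still vanishes on $\mathcal N$ and has a bounded self-adjoint inverse on $\mathcal N^\perp$.

*The $L^\infty$ and $L^1$ estimates.* By (3.1), $s\in\mathcal N^\perp$. Let $\varphi=L^{-1}s$. Since $k$ is bounded,
$$\|k*L_2\varphi\|_{L^\infty_xL^2_v}\le C\|\varphi\|_2\le C\|s\|_\infty .$$
Coercivity of $L_1$, applied at each $x$, gives the same bound for $\|\varphi\|_{L^\infty_xL^2_v}$. Now use
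$$\nu\varphi=\tfrac14s+L_3\varphi-k*L_2\varphi .$$
By Young's inequality, $L_2$ and $L_3$ map $L^{p_1}_v$ to $L^{p_2}_v$ when $1/p_1-1/p_2<1/d$. Finitely many iterations give $\|\varphi\|_\infty\le C\|s\|_\infty$. The orthogonal projection onto $\mathcal N$ is bounded on $L^\infty$, so duality gives $\|\varphi\|_1\le C\|s\|_1$.

Finally, put $c=2k1_{\Gamma_\alpha}\max(\bar\nabla\varphi,0)$. Since $\bar\nabla\varphi$ is odd under $\Theta$, we have $\operatorname{div}c=L\varphi=s$. On $\{c>0\}$, $\kappa\ge\alpha K(0)/2$. ∎

### 3.2. Construction of the approximations

**Proposition 3.2.** *Let $I(\pi,Q)<\infty$. There are regular pairs $(f^\delta,q^\delta)$ such that, as $\delta\to0$,*
$$\sup_td_{BL}(f^\delta_t,\pi_t)\to0,\qquad q^\delta\to Q,\qquad E(f^\delta_t)=E(f^\delta_0)\to\mathcal E(\pi),$$
$$\limsup H(f^\delta_0)\le H(\pi_0),\qquad\limsup J(f^\delta,q^\delta)\le J(\pi,Q).$$

*Proof.* Constants may depend on $(\pi,Q)$ but not on $\delta$. Put
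$$h=\delta^{8d+5},\qquad R=h^{-2},\qquad\ell=\log(1/\delta).$$
Extend $\pi$ beyond $T$ by free transport, with $Q=0$ there. The path $\pi$ is continuous by (2.2).

**Step 1: entropy truncation.** Let $Q^\delta$ be the restriction of $Q$ to $\{W\le\ell/4\}$. On this set,
$$r\le\delta^{-1/4},\qquad\kappa\ge\delta^{1/4},\qquad|v|+|v_*|\le\delta^{-1/4}.\tag{3.2}$$
By Lemma 2.5,
$$(Q-Q^\delta)(1)\le\frac4\ell\,Q(W1_{W>\ell/4})=o(1/\ell).\tag{3.3}$$

**Step 2: smoothing.** Let $G(x,v)$ be the product of $\eta_\delta(x)$ and the centred Gaussian density with covariance $\delta^4\mathrm{Id}$. Put $G_0=G1_{|v|\le\delta}$. Then $G\le C\delta^{-3d}$ and $\int(G-G_0)\le C\delta$.

For a measure $Y$ on $Z$, define $\mathsf MY$ by convolving with $G\otimes G$ in $X\times X$ and averaging over the times $[t,t+h]$. Define $\mathsf M_0$ in the same way with $G_0$. Set
$$u_t=\pi_t*G,\qquad F_t=\frac1h\int_t^{t+h}u_s\,ds,\qquad\bar m=\mathsf Mm^\pi,\qquad q^0=\mathsf M_0Q^\delta .$$
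The Gaussian on $\mathbb R^{2d}$ is invariant under $\Theta$, so $(\operatorname{div}Q)*G=\operatorname{div}(Q*(G\otimes G))$. Consequently
$$\mathcal DF=\operatorname{div}\mathsf MQ+\zeta,\qquad\zeta_t=\frac1h\int_t^{t+h}\pi_s*(v\cdot\nabla_xG)\,ds,\qquad\|\zeta\|_1\le C\delta.\tag{3.4}$$
The balance equation also gives
$$\|u_t-u_s\|_1\le4Q((s,t])+C(t-s)/\delta.\tag{3.5}$$
Since $\bar m$ is the time average of $\frac12u\otimes u$, integration of (3.5) yields
$$\|\bar m-\tfrac12F\otimes F\|_{L^1(Z)}\le Ch/\delta.\tag{3.6}$$

By (3.2), $q^0\le\delta^{-1/4}\bar m\le C\delta^{-6d-1}$. The operator $\mathsf M_0$ moves each point by $O(\delta)$. On the set (3.2), such a displacement changes $\kappa$ by $O(\delta^{3/4})$, hence $\log\kappa$ by $O(\delta^{1/2})$. Thus $\kappa\ge\frac12\delta^{1/4}$ and $|v|+|v_*|\le2\delta^{-1/4}$ on $\{q^0>0\}$. By dominated convergence,
$$q^0\to Q\ \text{ in }\mathcal M,\qquad\int q^0\log\kappa\to Q(\log\kappa).\tag{3.7}$$

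**Step 3: a conservative velocity truncation.** Write $v_0=1$. Choose bounded functions $\psi_0,\dots,\psi_d$ supported in $V_1$ such that
$$\int\psi_iv_j\,dv=1_{i=j},\qquad\int\psi_i|v|^2\,dv=0,\qquad0\le i,j\le d.$$
For suitable constants $c_1,c_2>0$, the function $\psi^R=c_1R^{-d-2}1_{V_R}-c_2R^{-2}\psi_0$ has zero mass, zero momentum and energy one. Define
$$n_i(t,x)=\int_{|v|>R}v_iF\,dv,\qquad z(t)=\mathcal E(\pi)+d\delta^4-\iint_{|v|\le R}|v|^2F_t\,dx\,dv,$$
$$b=\sum_{i=0}^dn_i\psi_i+z\psi^R,\qquad w=(1+|v|)^{-d-3},\qquad\hat f=1_{V_R}(F+\delta w)+b .$$

Since $E(u_t)=E(\pi_t)+d\delta^4$, we have $0\le z\le C$ and $|z'|\le C/h$. At every $(t,x)$,
$$\int(1+|v|^2)\big(F+h|\partial_tF|+h|\nabla_xF|\big)\,dv\le C\delta^{-d}.$$
Hence $|n_i|\le C\delta^{-d}/R$ and $|\partial_tn_i|+|\nabla_xn_i|\le C\delta^{-d}/(hR)\le C\delta$. The negative part of $b$ is supported in $V_1$ and is at most $C\delta^{-d}/R$. For small $\delta$ it follows that
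$$F+\tfrac12\delta w\le\hat f\le C\delta^{-3d}\ \text{ on }V_R,\qquad\sup_t\|\hat f_t-F_t\|_1+\|\mathcal Db\|_1\le C\delta.\tag{3.8}$$

By construction, $\int\hat f\,dv-\int F\,dv$ is a constant, and $\int v\hat f\,dv=\int vF\,dv$. Testing (2.1) with functions of $(t,x)$ shows that $\pi$ satisfies the continuity equation. Hence so do $F$ and $\hat f$. The total momentum of $\hat f$ is that of $\pi$, and its total energy is the constant $\mathcal E(\pi)+O(\delta)$.

**Step 4: the corrector.** Put $s=\mathcal D\hat f-\operatorname{div}q^0$. This function vanishes for $|v|>R$, and satisfies (3.1) by Step 3. The bounds on $q^0$ and on the derivatives of $F$ and $b$ give $\|s\|_\infty\le\delta^{-C}$. By (3.4),
$$s=1_{V_R}\big(\operatorname{div}(\mathsf MQ-q^0)+\zeta\big)+\mathcal Db .$$
Therefore (3.3) and (3.8) give $\|s\|_1=o(1/\ell)$. Lemma 3.1 provides $c\ge0$ with
$$\operatorname{div}c=s,\qquad\|c\|_1=o(1/\ell),\qquad\|c\|_\infty\le\delta^{-C},\qquad\kappa\ge1\text{ on }\{c>0\}.\tag{3.9}$$

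Set $\hat q=q^0+c$, so that $\mathcal D\hat f=\operatorname{div}\hat q$. Define $(f^\delta,q^\delta)$ by dividing $(\hat f,\hat q)$ by the constant total mass of $\hat f$, which is $1+O(\delta)$. This pair is regular and has the three stated convergence properties. The normalisation does not affect the remaining limits, so we estimate $(\hat f,\hat q)$.

**Step 5: the dynamical cost.** Let $\hat m=\frac12\hat f\otimes\hat f$. By (3.8) and (3.9), $\hat q\le\delta^{-C}\hat m$. Convexity of $q\mapsto q\log(q/\hat m)$ gives
$$\int\hat q\log\frac{\hat q}{\hat m}\le\int q^0\log\frac{q^0}{\bar m}+\int q^0\log\frac{\bar m}{\hat m}+C\ell\|c\|_1 .$$
The last term tends to zero by (3.9).

For the first term, use $\bar m\ge\mathsf M_0m^\pi$ and Jensen's inequality. Pointwise,
$$q^0\log(q^0/\bar m)\le\mathsf M_0\big((\log r)\,Q^\delta\big).$$
The integral of the right side tends to $Q(\log r)$ by Lemma 2.5.

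For the second term, (3.8) gives $\hat m\ge\frac12F\otimes F$ and $\hat m\ge\delta^{2d+2}/C$ on $\{q^0>0\}$. Hence, by (3.6),
$$\int q^0\log\frac{\bar m}{\hat m}\le\int q^0\,\frac{|\bar m-\frac12F\otimes F|}{\hat m}\le C\delta^{-8d-4}h=C\delta .$$

Finally, $-\int\hat q\log\kappa\le-\int q^0\log\kappa$ by (3.9), and $A^{f^\delta}(1)\to A^\pi(1)$ by Lemma 2.4. Formulas (3.7) and (2.9) now give $\limsup J(f^\delta,q^\delta)\le J(\pi,Q)$.

**Step 6: the initial entropy.** By (3.2) and (3.3), $Q([0,h])\le h\delta^{-1/4}+o(1/\ell)$. Thus (3.5) and (3.8) give $\|\hat f_0-u_0\|_1=o(1/\ell)$. Since $|\log\hat f_0|\le C\ell$ on $V_R$, convexity yields
$$H(\hat f_0)\le\iint_{|v|\le R}u_0\log u_0+o(1).$$
By (2.6) with $\Phi=|v|$, the integral of $u_0\log u_0$ over $|v|>R$ is at least $-o(1)$. Jensen's inequality gives $H(u_0)\le H(\pi_0)$, which completes the proof. ∎

### 3.3. The entropy inequality

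**Corollary 3.3.** *If $I(\pi,Q)<\infty$, then*
$$\sup_tH(\pi_t)\le H(\pi_0)+J(\pi,Q),$$
$$H(\pi_T)+\operatorname{Ent}(\Theta_\#Q|A^\pi)\le H(\pi_0)+J(\pi,Q).$$

*Proof.* For a regular pair, the chain rule along characteristics gives
$$H(f_t)-H(f_0)=\int1_{[0,t]}\,q\,\bar\nabla\log f=\operatorname{Ent}_t(q|A^f)-\operatorname{Ent}_t(\Theta_\#q|A^f).$$
Here $\operatorname{Ent}_t$ is computed on the times $[0,t]$, and we used $\kappa\circ\Theta=\kappa$. Apply this identity to the pairs of Proposition 3.2, and conclude by Lemma 2.4 and lower semicontinuity. ∎

## 4. Large deviation principle

### 4.1. The upper bound

**Lemma 4.1.** *The pairs $(\pi^N,Q^N)$ are exponentially tight and satisfy the upper bound with rate $I$. Moreover, $I$ is lower semicontinuous.*

*Proof.* Collisions conserve energy, so Chebyshev's inequality gives
$$\mathbb P(\mathcal E(\pi^N)>L)\le e^{-N(\beta L/2-C)}.\tag{4.1}$$
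On the complementary event, $\pi^N_t$ stays in a compact subset of $\mathcal P$. The total collision rate is at most $C_LN$, and collisions with $|v|\vee|v_*|>R$ occur at rate at most $C_LN/R$.

A counting process whose compensator is at most $\tau N$ exceeds $yN$ with probability at most $e^{-N(\lambda y-\tau e^\lambda)}$, for every $\lambda>0$. Apply this bound to all collisions, to the fast collisions, and to the collisions in each interval of a fine partition of $[0,T]$. Together with (2.2), this gives superexponential control of the mass and tails of $Q^N$ and of the modulus of continuity of $\pi^N$. These are the usual conditions for exponential tightness; see [10, Chapters 3 and 4].

It remains to prove the bound locally. For $\Phi\in C_c(Z)$, the functional
$$\Psi(\pi,Q)=S_{\varphi,\lambda}(\pi)+Q(\Phi)-A^\pi(e^\Phi-1)$$
is lower semicontinuous. The compensator of $NQ^N$ is $NA^{\pi^N}$, because $\kappa=0$ when $v=v_*$. The exponential martingale and (2.8) therefore give $\mathbb Ee^{N\Psi(\pi^N,Q^N)}=1$. Hence the open set $\{\Psi>y\}$ has probability at most $e^{-Ny}$. By (2.3) and (2.8), the supremum of these functionals is $S+J$.

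Suppose that $S+J$ is finite at a pair which is not admissible. Its flux charges no fixed time. By Lemma 2.4, for every $L$ it has a neighbourhood containing no admissible pair with $\mathcal E\le L$. Then (4.1) shows that the local rate is infinite.

This proves the upper bound. The same functionals and Lemma 2.4 show that the sublevel sets of $I$ are closed. ∎

### 4.2. The lower bound

**Lemma 4.2.** *If $(f,q)$ is regular and $\mathcal O$ is an open neighbourhood of it, then*
$$\liminf_{N\to\infty}\frac1N\log\mathbb P\big((\pi^N,Q^N)\in\mathcal O\big)\ge-\operatorname{Ent}(f_0|f^{\rm in})-J(f,q).$$

*Proof.* Write $q=gA^f$. Under a new law $\tilde{\mathbb P}$, start from independent particles with density $f_0$ and replace $\kappa$ by $g\kappa$. All velocities stay in $V_R$, and $g\kappa\le C_*$ for some constant $C_*$.

We recall the classical hierarchy argument. Let $\mathsf U_t$ denote free transport, which is an isometry of $L^1$. The $j$-particle marginals satisfy
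$$F^N_j(t)=\mathsf U_tf_0^{\otimes j}+\int_0^t\mathsf U_{t-s}\Big(\frac1N\mathcal L_jF^N_j+\frac{N-j}N\mathcal C_jF^N_{j+1}\Big)(s)\,ds .$$
The operator $\mathcal L_j$ describes collisions among the first $j$ particles, and $\mathcal C_j$ their collisions with one further particle. Their $L^1$ norms are at most $C_*j^2$ and $2C_*j$. Since $\mathcal Df=\operatorname{div}(gA^f)$, the products $f^{\otimes j}$ solve the limiting hierarchy.

Thus $D_j(t)=\limsup_N\|F^N_j(t)-f_t^{\otimes j}\|_1$ satisfies $D_j\le2$ and
$$D_j(t)\le D_j(t_0)+2C_*j\int_{t_0}^tD_{j+1}(s)\,ds .$$
If all $D_j(t_0)$ vanish, then $n$ iterations give
$$D_j(t)\le2\binom{j+n-1}{n}\big(2C_*(t-t_0)\big)^n .$$
This tends to zero when $2C_*(t-t_0)<1$. Hence $D_j=0$ on $[0,T]$.

The case $j=2$ gives $\pi^N_t\to f_t$ in probability for each $t$. For bounded $\Phi$, the case $j=4$ shows that the compensator of $Q^N(\Phi)$ converges to $\int q\Phi$. The remaining martingale has variance $O(1/N)$. By (2.2), the convergence of $\pi^N$ is uniform in time. Therefore the event $\Omega_N=\{(\pi^N,Q^N)\in\mathcal O\}$ satisfies $\tilde{\mathbb P}(\Omega_N)\to1$.

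Girsanov's formula for point processes and the case $j=2$ give
$$\frac1N\operatorname{Ent}(\tilde{\mathbb P}|\mathbb P)=\operatorname{Ent}(f_0|f^{\rm in})+\tilde{\mathbb E}\,A^{\pi^N}(l(g))\longrightarrow\operatorname{Ent}(f_0|f^{\rm in})+J(f,q).$$
The claim follows from the entropy inequality
$$\log\mathbb P(\Omega_N)\ge-\frac{\operatorname{Ent}(\tilde{\mathbb P}|\mathbb P)+\log2}{\tilde{\mathbb P}(\Omega_N)}.\qquad∎$$

*Proof of Theorem 1.1.* Let $\mathcal O$ be open, and let $(\pi,Q)\in\mathcal O$ have finite rate. The pairs of Proposition 3.2 lie in $\mathcal O$ for small $\delta$. Since $U=o(|v|^2)$ and the energies are bounded, $\int Uf_0^\delta\to\pi_0(U)$. By (2.7),
$$\limsup_{\delta\to0}\big(\operatorname{Ent}(f^\delta_0|f^{\rm in})+J(f^\delta,q^\delta)\big)\le I(\pi,Q).$$
Lemma 4.2 gives the lower bound, and Lemma 4.1 gives the upper bound. The lower bound and exponential tightness make the closed sublevel sets of $I$ compact. ∎

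## 5. The Boltzmann limit

### 5.1. Compactness and identification of the limit

We use the averaging lemma of [11] in the form given in [7]. Suppose that $(u_n)$ is weakly relatively compact in $L^1((0,T)\times X)$ and that $(\mathcal Du_n)$ is weakly relatively compact in $L^1_{\rm loc}$. Then $\int u_n\psi\,dv$ is relatively compact in $L^1((0,T)\times\mathbb T^d)$ for every bounded $\psi(v)$.

**Proposition 5.1.** *Let $\varepsilon_n\to0$ and $\sup_nI_{\varepsilon_n}(f_n,Q_n)<\infty$. Then a subsequence of $(f_n)$ converges in $C([0,T];\mathcal P)$ to a path $f$ with*
$$\mathcal I(f)\le\liminf_nI_{\varepsilon_n}(f_n,Q_n).$$

*Proof.* We start from a subsequence attaining the lower limit, and extract further subsequences without relabelling. Write $A_n$ for $A^{f_n}$ with kernel $K_{\varepsilon_n}$. By Corollary 3.3, the paths $f_n$ have densities and
$$\sup_t\int f_n(1+|v|^2+|\log f_n|)+\operatorname{Ent}(Q_n|A_n)+\operatorname{Ent}(\Theta_\#Q_n|A_n)\le C.\tag{5.1}$$
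In particular, $(1+|v|)f_n$ and $\rho_n=\int(1+|v|)f_n\,dv$ are weakly relatively compact in $L^1$.

Write $x_*=x+\varepsilon_ny$, and give $y$ the probability law $(\eta*\eta)(y)\,dy$. In the variables $(t,x,y,v,v_*,\omega)$, the measure $A_n$ has density
$$a_n=\tfrac12B\,f_n(t,x,v)\,f_n(t,x+\varepsilon_ny,v_*).$$
Let $q_n$ be the density of $Q_n$, and $q_n^\pm$ those of $Q_n^\pm$.

**Step 1: compactness.** By (2.5) and (5.1), for $\Lambda\ge e^2$,
$$q_n^\pm\le\Lambda(1+|v|)\,f_n\,(K_{\varepsilon_n}*\rho_n)+w_{n,\Lambda},\qquad\|w_{n,\Lambda}\|_1\le C/\log\Lambda.\tag{5.2}$$
Hence, for each integer $M$, the functions $1_{f_n<M}\,q_n^\pm$ are uniformly integrable on bounded sets. The chain rule along characteristics gives
$$\mathcal D(f_n\wedge M)=1_{f_n<M}(q_n^+-q_n^-).\tag{5.3}$$
Also $\sup_t\|f_n-f_n\wedge M\|_1\le C/\log M$. The Arzelà–Ascoli theorem now gives $f_n\to f$ in $C([0,T];\mathcal P)$. The limit has densities and constant momentum, and $S(f)\le\liminf S(f_n)$.

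Apply the averaging lemma to (5.3) and use (5.1). Whenever $|\psi|\le C(1+|v|)$, we obtain
$$\int f_n\psi\,dv\to\int f\psi\,dv\quad\text{in }L^1((0,T)\times\mathbb T^d).\tag{5.4}$$
In particular, $\rho_n\to\rho:=\int(1+|v|)f\,dv$ in $L^1$.

**Step 2: the limiting flux.** Let $\chi$ be continuous and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For integers $j\ge1$ put
$$\chi^j_n=\chi\big(\rho_n(t,x)/j\big)\,\chi\big(\rho_n(t,x+\varepsilon_ny)/j\big),\qquad\chi^j=\chi(\rho/j)^2 .$$

Consider the set where one of $|v|$, $|v_*|$ and the two factors $f_n$ exceeds $M$. The integral of $\chi^j_na_n$ over this set is at most
$$Cj\int(1+|v|)f_n\,1_{|v|\vee f_n>M},$$
which tends to zero as $M\to\infty$, uniformly in $n$. Thus $(\chi^j_na_n)_n$ is weakly relatively compact in $L^1$. Testing $\chi_n^jf_nf_{n*}$ against products $\Phi(t,x,y,\omega)\psi(v)\psi_*(v_*)$ and using (5.4), we identify its limit as $\chi^ja^f$.

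By (2.5), $(\chi^j_nq_n)_n$ is also weakly relatively compact. Let $q^j$ be the average in $y$ of its weak limit. These local fluxes increase with $j$ to some $q$. Convexity, weak lower semicontinuity and $\chi_n^j\le1$ give
$$\operatorname{Ent}(q^j|\chi^ja^f)\le\liminf_n\operatorname{Ent}(Q_n|A_n).$$
Letting $j\to\infty$, Fatou's lemma yields
$$\operatorname{Ent}(q|a^f)\le\liminf_nJ_{\varepsilon_n}(f_n,Q_n).\tag{5.5}$$
It remains to show that $(f,q)$ is mild.

**Step 3: the gain and loss terms.** Let $u^M$, $p^{\pm,M}$ and $p^{\pm,M,j}$ be the local weak limits of
$$f_n\wedge M,\qquad1_{f_n<M}\,q_n^\pm,\qquad1_{f_n<M}\,(\chi^j_nq_n)^\pm .$$
By (5.3), the first convergence holds at every time, and
$$\mathcal Du^M=p^{+,M}-p^{-,M},\qquad u^M_t\uparrow f_t.\tag{5.6}$$

The functions $p^{\pm,M,j}$ increase in both indices. For fixed $j$, the sequence $(\chi^j_nq_n)^\pm$ is uniformly integrable and converges weakly to $(q^j)^\pm$. Since $|\{f_n\ge M\}|\le T/M$, we get $p^{\pm,M,j}\uparrow(q^j)^\pm$ as $M\to\infty$.

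For fixed $M$ and $L$, apply (2.5) to $Q_n$ and $\Theta_\#Q_n$. Since $\chi_n^j$ is invariant under $\Theta$,
$$\int_{|v|\le L}1_{f_n<M}\big((1-\chi^j_n)q_n\big)^\pm\le\frac C{\log\Lambda}+C_L\Lambda M\int(1-\chi^j_n)\big(\rho_n(t,x)+\rho_n(t,x+\varepsilon_ny)\big).$$
The set of $(t,x,y)$ where $\chi^j_n\ne1$ has measure at most $C/j$. Hence the last integral tends to zero as $j\to\infty$, uniformly in $n$. Letting $\Lambda\to\infty$ afterwards shows that $p^{\pm,M,j}\uparrow p^{\pm,M}$. Exchanging the two monotone limits gives
$$p^{\pm,M}\uparrow q^\pm.\tag{5.7}$$

**Step 4: integrability along characteristics.** Multiply (5.2), with $\Lambda=e^2$, by $1_{f_n<M}$. Since $K_{\varepsilon_n}*\rho_n\to\rho$ strongly, passage to the limit gives
$$p^{-,M}\le C(1+|v|)\rho\,u^M+w^M,\qquad w^M\ge0,\quad\|w^M\|_1\le C,$$
with $C$ independent of $M$.

Write $u^\sharp(t,x,v)=u(t,x+tv,v)$, and take the version of $u^{M\sharp}$ which is absolutely continuous in time. By (5.6),
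$$\sup_t\log(1+u^{M\sharp}_t)\le\log(1+f^\sharp_T)+\int_0^T\big(C(1+|v|)\rho+w^M\big)^\sharp\,dt .$$
The right side is bounded in $L^1_{\rm loc}(X)$, uniformly in $M$. By monotone convergence, $f$ is essentially bounded along almost every characteristic.

By (2.5) and (5.5), $q^-$ is at most $C(1+|v|)\rho f$ plus an integrable function. It is therefore integrable along almost every characteristic. Integrate (5.6) along characteristics and let $M\to\infty$, using (5.7). This shows that $q^+$ is integrable along almost every characteristic as well, and that $(f,q)$ is mild. Together with (5.5), this proves the proposition. ∎

### 5.2. Delocalisation of a flux

**Proposition 5.2.** *Let $f\in\mathcal R$ satisfy $\mathcal I(f)<\infty$, and let $(f,q)$ be mild with $\operatorname{Ent}(q|a^f)<\infty$. Then there are fluxes $Q_\varepsilon$ such that $(f,Q_\varepsilon)$ is admissible and*
$$\limsup_{\varepsilon\to0}J_\varepsilon(f,Q_\varepsilon)\le\operatorname{Ent}(q|a^f).$$

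*Proof.* Write $a=a^f$.

*Integrability.* By (1.2) and (2.4), $a$ and $q$ are integrable and
$$\int q\,\log\big[(1+|v|+f)(1+|v_*|+f_*)\big]<\infty.\tag{5.8}$$
In particular, the mild equation implies (2.1) for $(f,q)$.

By (5.8), the positive parts of $\log f$, $\log f_*$ and $\log B$ are $q$-integrable. So is $|\log(q/a)|$, and hence so is $\log^+q$. Applying (2.6) with
$$\Phi=(2d+1)\log(1+|v|+|v_*|)$$
shows that $\log^-q$ is also $q$-integrable. Thus $\log a\in L^1(q)$. Since $2a=Bff_*$, each of $\log f$, $\log f_*$ and $\log B$ belongs to $L^1(q)$.

*The flux.* We suppress the variables $(t,v,v_*,\omega)$. Put $q^\varepsilon=\eta_\varepsilon*q$, where the convolution acts in $x$. With the convention $0/0=0$, define
$$P(x,x_*,y)=\eta_\varepsilon(x-y)\,\eta_\varepsilon(x_*-y)\,\frac{q(x)\,q(x_*)}{q^\varepsilon(y)},\qquad Q_\varepsilon=\int P\,dy .$$
The marginals of $P$ in $x$, $x_*$ and $y$ are $q$, $q$ and $q^\varepsilon$. Each term of $\bar\nabla\varphi$ involves only one of the two positions. Hence $\operatorname{div}Q_\varepsilon=\operatorname{div}q$, and $(f,Q_\varepsilon)$ is admissible. Also $Q_\varepsilon(1)=\int q$.

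*The cost.* The reference density $A_\varepsilon^f$ is the integral in $y$ of
$$\tfrac12B\,\eta_\varepsilon(x-y)\,\eta_\varepsilon(x_*-y)\,f(x,v)\,f(x_*,v_*).$$
The log-sum inequality in $y$ and the three marginals of $P$ give
$$\begin{aligned}\int Q_\varepsilon\log\frac{Q_\varepsilon}{A^f_\varepsilon}&\le\int P\log\frac{2\,q(x)\,q(x_*)}{q^\varepsilon(y)\,B\,f(x,v)\,f(x_*,v_*)}\\&=\int q\log\frac qa+\int q\log q-\int q^\varepsilon\log q^\varepsilon .\end{aligned}$$
We have $q^\varepsilon\to q$ in $L^1$ and $\int q^\varepsilon\Phi=\int q\Phi$. By (2.6) and Fatou's lemma,
$$\liminf_{\varepsilon\to0}\int q^\varepsilon\log q^\varepsilon\ge\int q\log q .$$
Finally, (1.2) implies that $\eta_\varepsilon*f\to f$ in $L^2_{t,x}\big(L^1((1+|v|)\,dv)\big)$. Therefore
$$A^f_\varepsilon(1)=\tfrac12\int B\,(\eta_\varepsilon*f)\,(\eta_\varepsilon*f)_*\to\int a .$$
Adding these estimates proves the claim. ∎

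### 5.3. Proof of the limit theorem

*Proof of Theorem 1.2.* By Theorem 1.1 and the contraction principle, $\pi^N$ satisfies the large deviation principle under $\mathbb P_\varepsilon$ with rate $\bar I_\varepsilon(\pi)=\inf_QI_\varepsilon(\pi,Q)$.

Let $\mathcal F$ be closed. Applying Proposition 5.1 to near-minimisers gives
$$\liminf_{\varepsilon\to0}\inf_{\mathcal F}\bar I_\varepsilon\ge\inf_{\mathcal F}\mathcal I,$$
which is the upper bound.

Let $\mathcal G$ be open and $f\in\mathcal G\cap\mathcal R$. Proposition 5.2 gives $\limsup_{\varepsilon\to0}\bar I_\varepsilon(f)\le\mathcal I(f)$. Taking the infimum over $f$ proves the lower bound. ∎
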